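# Algebraic cycles from Floer torsion, and Lagrangians in projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a monotone Lagrangian torus with superpotential $W$ in a closed symplectic manifold of odd complex dimension, and let $K$ be another monotone Lagrangian, with disc count $\lambda$. We show that $p$-torsion in the Floer cohomology of $K$ is governed by an algebraic cycle on the smooth complex fibre $W^{-1}(\lambda)$. The proof lifts Smith's description of toroidal Fukaya summands to mixed characteristic. As an application we bound disc counts and torsion primes uniformly in $K$. For each odd $n\geq3$, spin Lagrangian homology spheres in $\mathbb{CP}^n$ have zero Floer cohomology in characteristic $0$ and in all but finitely many other characteristics. In $\mathbb{CP}^3$ the only odd exception is $5$, and the disc count must then be $\pm3$, as for the Chiang Lagrangian. When local systems are allowed, the exceptional disc counts in $\mathbb{CP}^3$ are fourth roots of singular moduli.

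## 1. Introduction

### 1.1. Statement of results

Let $X$ be a closed, simply connected, monotone symplectic manifold of dimension $2n$. Throughout, Lagrangians are closed, connected, monotone, oriented and spin. A *brane* over a ring $A$ is a Lagrangian $K$ with a rank-1 local system over $A$. It has a $\mathbb Z/2$-graded Floer cohomology $HF^*(K,K;A)$. It also has a *disc count* $\lambda\in A$, the number of Maslov index 2 discs through a point of $K$, weighted by monodromy. We ask which disc counts, and which torsion primes in Floer cohomology, occur as $K$ ranges over all Lagrangians in $X$.

Over a field, $HF^*(K,K)$ vanishes unless $\lambda$ is an eigenvalue of quantum multiplication by $c_1(X)$. This is due to Auroux, Kontsevich and Seidel; see [She, §2]. For a brane over $\mathbb Z$ reduced modulo $p$ it is only a congruence, which bounds neither $\lambda$ nor $p$.

**Example 1.1.** In $\mathbb{CP}^3$ the congruence is $\lambda^4\equiv256 \pmod p$. The Chiang Lagrangian is a rational homology sphere in $\mathbb{CP}^3$. By classifying its discs, Evans and Lekili [EL] found that $\lambda=\pm3$ and $HF^*(K,K;\mathbb Z)=\mathbb Z/5$. We will see that the numbers $3$ and $5$ are forced by the ambient manifold.

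Suppose that $X$ contains a monotone torus $L$. Its superpotential $W$ is a regular function on the algebraic torus $T$ of rank-1 local systems on $L$, and has integer coefficients. Extending work of Sanda [San], Smith [S1] showed that every isolated critical point of $W$, over any field, splits off a summand of the Fukaya category. This *toroidal summand* is the category of matrix factorisations of the singularity. Our main result is that toroidal summands in characteristic $p$ control the complex geometry of the *smooth* fibres $F_\lambda=\{W=\lambda\}\subset T$.

Let $A\subset\mathbb C$ be the ring of integers of a number field. Let $\mathfrak p$ be a non-zero prime of $A$, and $k$ an algebraic closure of $A/\mathfrak p$. When the lengths are finite, put
$$\chi_{\mathfrak p}(K)=\operatorname{length}HF^0(K,K;A_{\mathfrak p})-\operatorname{length}HF^1(K,K;A_{\mathfrak p}).$$

**Theorem A** (Section 3.2). *Let $n=2r+1\geq3$, and let $K$ be a brane over $A$ whose disc count $\lambda$ is not a complex critical value of $W$. There is an algebraic vector bundle $E_K$ on $F_\lambda$, defined over the fraction field of $A$, with the following property.*

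*Suppose that $\mathfrak p$ has odd residue characteristic, and that over $k$ the brane $K$ lies in the toroidal summand of a non-degenerate critical point $\rho$. Let $c$ be the critical value of the $\mathfrak p$-adic lift of $\rho$, and let $\mu$ be the pairing of $\operatorname{ch}_r(E_K)$ with the vanishing cycle of $\rho$. Then $\mu$ is an integer, and*
$$\chi_{\mathfrak p}(K)=\tfrac12\,\mu^2\,v_{\mathfrak p}(\lambda-c),\qquad \dim HF^*(K,K;k)=2m^2,$$
*for an integer $m\geq|\mu|$ with $m\equiv\mu\pmod 2$.*

*In particular, if $\chi_{\mathfrak p}(K)\neq0$, or if $\dim HF^*(K,K;k)$ is not divisible by $8$, then $F_\lambda$ carries an algebraic cycle of codimension $r$ which is not homologous to zero.*

The vanishing cycle is defined in Section 2.3. For $n=3$ we also treat degenerate critical points and the prime $2$; see Proposition 3.3.

**Remark 1.2.** The eigenvalue congruence was used in [EL] and [S3] to restrict $p$ for particular homogeneous Lagrangians, once $\lambda$ had been computed. Reidemeister torsion of Floer complexes was studied by Charette [Cha]. The formula for $\chi_{\mathfrak p}$ is a mixed-characteristic relative of the index theorem of Buchweitz and van Straten [BvS]. Sheridan and I. Smith [SS] used K-theory classes on the mirror to obstruct Lagrangians in K3 surfaces. We know of no earlier bound on $\lambda$ or $p$ of the kind given below.

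### 1.2. Mirror symmetry picture

Mirror symmetry compares branes of disc count $\lambda$ with the singularity category of $F_\lambda$, which is zero when $F_\lambda$ is smooth. But the Floer complex between $K$ and $L$ is an actual matrix factorisation of $W-\lambda$. Its cokernel is a vector bundle on $F_\lambda$, and this bundle can have non-zero Chern classes although it vanishes in the singularity category.

Over $\operatorname{Spec}A$, the smooth complex fibre and a singular fibre modulo $\mathfrak p$ belong to one scheme. Floer torsion at $\mathfrak p$ measures how the bundle fails to extend across the singular point, and thereby detects a Chern class in characteristic $0$. Fibres carrying such classes are rare, so $\lambda$ is constrained.

For $\mathbb{CP}^3$ the fibres are open K3 surfaces, and the relevant ones have complex multiplication. The factorisation $3^4-256=-5^2\cdot7$ behind Example 1.1 is then a difference of singular moduli, of the type studied by Gross and Zagier [GZ].

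### 1.3. Constraints on Lagrangians in projective space

Every summand of the Fukaya category of $\mathbb{CP}^n$ is toroidal, so there our results apply to all Lagrangians.

**Theorem B** (Section 5.1). *Let $n\geq3$ be odd, and let $K\subset\mathbb{CP}^n$ be a Lagrangian.*

*(i) For every rank-1 local system over $\mathbb C$, the dimension of $HF^*(K,K;\mathbb C)$ is divisible by $8$.*

*(ii) Give $K$ the trivial local system. Suppose that $p\nmid n+1$ and that $\dim HF^*(K,K;\mathbb F_p)$ is not divisible by $8$. Then $\lambda^{n+1}-(n+1)^{n+1}$ is a non-zero multiple of $p^2$, and $|\lambda|\leq C_n$ for a constant $C_n$ depending only on $n$. If $n\equiv3\pmod4$ one can take $C_n=n$.*

The dimension of Floer cohomology is at most the total Betti number, which gives the following.

**Corollary C.** *For each odd $n\geq3$ there is a finite set of primes $\Pi_n$ with the following property. If $\operatorname{char}k\notin\Pi_n$, then every Lagrangian $K\subset\mathbb{CP}^n$ with $\dim H^*(K;k)<8$ and trivial local system has $HF^*(K,K;k)=0$. This applies in particular to $k$-homology spheres.* ∎

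In dimension three the answer is sharp.

**Theorem D** (Section 5.2). *Let $K\subset\mathbb{CP}^3$ carry the trivial local system.*

*(i) If $p$ is odd and $\dim HF^*(K,K;\mathbb F_p)$ is not divisible by $8$, then $p=5$ and $\lambda=\pm3$.*

*(ii) Suppose that $HF^*(K,K;\mathbb Z)$ is finite, as it is for every rational homology sphere, and that $|HF^0|\neq|HF^1|$. Then either $\lambda=0$ and $|HF^0|/|HF^1|$ is a power of $2$, or $\lambda=\pm3$ and this ratio is a power of $5$.*

The two cases of (ii) are realised by $\mathbb{RP}^3$ and by the Chiang Lagrangian.

To treat general local systems, put $f(\tau)=(\eta(\tau)/\eta(2\tau))^{24}$ and $t=(f+64)^2/f$. The function $t$ is a Hauptmodul for $\Gamma_0(2)^+$.

**Theorem E** (Section 5.3). *Let $K\subset\mathbb{CP}^3$ be a brane over $A$, and suppose that some $\chi_{\mathfrak p}(K)$ is defined and non-zero. Then $\lambda^4=t(\tau)$ for an imaginary quadratic $\tau$. Moreover, for all but finitely many $p$, every brane in $\mathbb{CP}^3$ over $\overline{\mathbb F}_p$ has Floer cohomology of dimension divisible by $8$.*

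**Remark 1.3.** The hypothesis on the dimension cannot be weakened to non-vanishing. Pascaleff and Tonkonog [PT] construct a torus in $\mathbb{CP}^3$ with potential $u+(1+x+y)^3/(xyu^3)$. With the trivial local system it has $\lambda=28$, and its Floer cohomology over $\mathbb F_5$ has dimension $8$.

Our results have two further limitations. The finite set of primes in Theorem E is not effective, and primes dividing $n+1$ are analysed only for $n=3$.

### 1.4. Structure of the paper

Section 2 classifies matrix factorisations near a node in mixed characteristic. Section 3 combines this with Smith's theorem to prove Theorem A. Section 4 finds the restrictions on algebraic cycles in the mirror of $\mathbb{CP}^n$. Section 5 deduces Theorems B, D and E.

## 2. Matrix factorisations over a valuation ring

### 2.1. Preliminaries

Let $P$ be a regular domain and $0\neq w\in P$. A matrix factorisation of $w$ is a finite free $\mathbb Z/2$-graded $P$-module $M$ with an odd endomorphism $D$ satisfying $D^2=w$. Write $\operatorname{cok}M$ for the cokernel of $D\colon M^1\to M^0$. We use the following standard facts; see [Eis].

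- The module $\operatorname{cok}M$ is locally free on the regular locus of $\{w=0\}$.
- If $(P,\mathfrak m)$ is local, then $M$ is the sum of a contractible factorisation, whose cokernel is free over $P/w$, and a *reduced* one, whose differential has entries in $\mathfrak m$. In particular, $M$ is contractible unless $w\in\mathfrak m^2$.
- The partial derivatives of $w$ annihilate $H^*\operatorname{End}(M)$.

We also use that finitely generated modules over a Noetherian local ring are isomorphic if their completions are.

Let $\mathcal O$ be a complete discrete valuation ring with uniformiser $\pi$ and valuation $v$. Assume that its fraction field $\mathbb K$ has characteristic $0$, and that its residue field $k$ is algebraically closed of characteristic $p>0$. For a $\mathbb Z/2$-graded complex with cohomology of finite length, put $\chi=\operatorname{length}H^0-\operatorname{length}H^1$.

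**Lemma 2.1.** *Consider a chain map between complexes of torsion-free $\mathcal O$-modules with finitely generated cohomology. If it is a quasi-isomorphism modulo $\pi$, then it is a quasi-isomorphism.*

*Proof.* Multiplication by $\pi$ is surjective on the cohomology of the cone. Apply Nakayama's lemma. ∎

### 2.2. A normal form

For the rest of this section, $p\neq2$ and $n=2r+1\geq3$. Put
$$q=x_1y_1+\dots+x_ry_r+z^2,\qquad N=(x_1,y_1)\otimes\dots\otimes(x_r,y_r)\otimes(z,z),$$
where $(g,h)$ denotes the rank-one factorisation of $gh$. Let $D_0$ be the differential of $N$. Let $\varepsilon$ be the odd endomorphism $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ of the last factor. It anticommutes with $D_0$, and $\varepsilon^2=-1$.

Knörrer's theorem [Kn] describes factorisations of $q$ over power series with coefficients in an algebraically closed field of characteristic different from $2$. Every reduced one is isomorphic to some $N^{\oplus m}$, and $H^*\operatorname{End}(N)$ has basis $1,\varepsilon$. We call $m$ the *multiplicity*. The restriction of a factorisation of multiplicity $m$ to the origin has cohomology of dimension $2^{r+1}m$.

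For an $m\times m$ matrix $Z$ over $\mathcal O$, let $N(Z)$ be $N^{\oplus m}$ with the operator $D_Z=D_0+Z\varepsilon$. Then $D_Z^2=q-Z^2$.

**Proposition 2.2.** *Let $a\in\pi\mathcal O$. Every reduced factorisation of $q-a$ over $\mathcal O[[x,y,z]]$ is isomorphic to some $N(Z)$ with $Z\equiv0\pmod\pi$ and $Z^2=a$.*

*Proof.* By Knörrer's theorem we may assume that $D\equiv D_0\pmod\pi$. Suppose inductively that $D=D_Z+\pi^jD'$, with $j\geq1$ and $Z\equiv0\pmod\pi$. Squaring gives
$$Z^2-a\equiv\pi^j(D_0D'+D'D_0)\pmod{\pi^{j+1}}.$$
The left side is constant in $x,y,z$, and the right side vanishes at the origin. So both sides are zero modulo $\pi^{j+1}$.

Hence $D'$ is closed modulo $\pi$. We can therefore write $D'\equiv Z'\varepsilon+D_0g-gD_0\pmod\pi$, with $Z'$ constant and $g$ even. Conjugating by $1+\pi^jg$ and replacing $Z$ by $Z+\pi^jZ'$ increases $j$ by one. The process converges $\pi$-adically. In the limit $D=D_Z$, which forces $Z^2=a$. ∎

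Suppose now that $a\neq0$, and choose a square root $b$ of $a$. Over $\mathbb K(b)$ the matrix $Z$ is diagonalisable with eigenvalues $\pm b$. Let $m_\pm$ be their multiplicities.

**Lemma 2.3.** *We have $\chi(\operatorname{End}N(Z))=\tfrac12(m_+-m_-)^2\,v(a)$.*

*Proof.* Both sides scale by the ramification index under a finite extension of $\mathcal O$, so we may assume that $b\in\mathcal O$.

Let $\Lambda=\operatorname{Mat}_m(\mathcal O)$. Then $\Lambda\oplus\Lambda\varepsilon$ is a subcomplex of $\operatorname{End}N(Z)$, with differential
$$g\mapsto(Zg-gZ)\varepsilon,\qquad g\varepsilon\mapsto-(Zg+gZ).$$
The inclusion is a quasi-isomorphism modulo $\pi$. The cohomology of $\operatorname{End}N(Z)$ is annihilated by all the variables, so it is finitely generated over $\mathcal O$. By Lemma 2.1 the inclusion is a quasi-isomorphism.

The same formulae define a complex for any module with two commuting operators $Zg-gZ$ and $Zg+gZ$ whose product is zero. Its Euler characteristic is additive in the module, and vanishes on modules of finite length. So we may replace $\Lambda$ by the lattice spanned by the matrix units of an eigenbasis of $Z$.

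Each of the $m_+^2+m_-^2$ units in the diagonal blocks then contributes $\mathcal O/2b$ to $H^0$. Each of the other $2m_+m_-$ units contributes $\mathcal O/2b$ to $H^1$. ∎

### 2.3. The vanishing cycle

Let $W$ be a Laurent polynomial in $n$ variables over $\mathcal O$, with a non-degenerate critical point $\rho$ over $k$. By Hensel's lemma, $\rho$ lifts to a critical point over $\mathcal O$. Let $c$ be its critical value. Completing squares gives coordinates on the henselisation of the torus at $\rho$ in which $W=c+q$.

Take $\lambda\in\mathcal O$ such that $a=\lambda-c$ lies in $\pi\mathcal O$ and $F=\{W=\lambda\}_{\overline{\mathbb K}}$ is smooth. In particular $a\neq0$. Let $R^h$ be the henselian local ring of $\{W=\lambda\}$ at $\rho$, and put $U=\operatorname{Spec}(R^h\otimes_{\mathcal O}\overline{\mathbb K})$. The scheme $U$ maps both to $F$ and to the affine quadric $Y=\{q=a\}_{\overline{\mathbb K}}$.

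Fix a prime $\ell\neq p$. Deligne's computation of nearby cycles at an ordinary double point [SGA7, XV, §2.2] says that $U\to Y$ induces an isomorphism on $\ell$-adic cohomology.

The group $H^{2r}(Y,\mathbb Q_\ell(r))$ is one-dimensional, spanned by the class of either of the linear spaces $\Lambda_\pm=\{x=0,\ z=\pm b\}$. Indeed, over $\mathbb C$ the quadric retracts to a sphere which meets each of them transversely in one point. We have $[\Lambda_+]+[\Lambda_-]=0$, since their union is the complete intersection $\{x=0\}$.

Restriction to $U$, with $[\Lambda_+]$ as basis, therefore defines a linear map
$$\delta\colon H^{2r}(F,\mathbb Q_\ell(r))\to\mathbb Q_\ell.$$
We call this *pairing with the vanishing cycle*. Its sign will not matter.

**Proposition 2.4.** *Let $M$ be a factorisation of $W-\lambda$ over the Laurent polynomial ring of $\mathcal O$. Let $\widehat M$ be its completion at $\rho$, and let $m$ be the multiplicity of $\widehat M/\pi$. Put $\mu=\delta(\operatorname{ch}_r(\operatorname{cok}M|_F))$. Then $\mu$ is an integer, $|\mu|\leq m$, $\mu\equiv m\pmod2$, and*
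$$\chi(\operatorname{End}\widehat M)=\tfrac12\mu^2v(a).$$

*Proof.* By Proposition 2.2, $\widehat M$ is the sum of some $N(Z)$ and a contractible factorisation. Since $m=m_++m_-$, Lemma 2.3 reduces us to showing that $\mu=\pm(m_+-m_-)$.

The entries of $N(Z)$ are polynomials, so $\operatorname{cok}N(Z)$ is defined over $R^h$. After completion, $\operatorname{cok}M$ is isomorphic to the sum of $\operatorname{cok}N(Z)$ and a free module. The same therefore holds over $R^h$, and we may compute $\mu$ using $N(Z)$ on $Y$.

Over $\overline{\mathbb K}$ we have $N(Z)\cong N(b)^{\oplus m_+}\oplus N(-b)^{\oplus m_-}$. The factorisations $N(\pm b)$ are the Koszul factorisations of the regular sequences cutting out $\Lambda_\pm$. Their cokernels are therefore syzygy modules of $\mathcal O_{\Lambda_\pm}$ on $Y$ [Eis, §7]. Modulo multiples of $[\mathcal O_Y]$, their K-theory classes are $[\mathcal O_{\Lambda_\pm}]$ up to a common sign. Hence
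$$\operatorname{ch}_r(\operatorname{cok}N(Z))=\pm\big(m_+[\Lambda_+]+m_-[\Lambda_-]\big)=\pm(m_+-m_-)[\Lambda_+].\qquad∎$$

## 3. Proof of the main result

### 3.1. The mirror factorisation

The localised mirror functor of Cho, Hong and Lau [CHL] sends a brane $K$ of disc count $\lambda$ to a factorisation $M_K$ of $W-\lambda$. This is the Floer complex between $K$ and $L$, where $L$ carries the tautological local system over the group ring of $H_1(L;\mathbb Z)$. On morphisms the functor gives a chain map
$$\Phi\colon CF^*(K,K)\to\operatorname{End}(M_K).$$

Both $M_K$ and $\Phi$ are given by finite signed counts of discs, weighted by monodromy. For a brane over a ring $A$ they are therefore defined over $A[H_1(L;\mathbb Z)]$, and they commute with change of ring. We let $E_K$ be the restriction of $\operatorname{cok}M_K$ to the smooth locus $F_\lambda^\circ$ of $F_\lambda$.

**Theorem 3.1** (Smith [S1, Theorems A and C, §3.1], using [S2, Theorem 5]). *Let $\rho$ be an isolated critical point of $W$ over a field $k$. The local Jacobian ring at $\rho$ is a factor of $QH^*(X;k)$, and $(L,\rho)$ split-generates the corresponding summand of the Fukaya category. The localised mirror functor, followed by completion at $\rho$, is a quasi-isomorphism on the endomorphisms of $(L,\rho)$.*

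A functor which is fully faithful on a split-generator is fully faithful. So for every brane in this summand, the completion of $\Phi$ at $\rho$ is a quasi-isomorphism.

Now let $A$, $\mathfrak p$ and $k$ be as in Section 1.1. Let $\mathcal O$ be the completion of the strict henselisation of $A_{\mathfrak p}$. It is unramified over $A_{\mathfrak p}$, so tensoring with it preserves lengths. For $\rho\in T(k)$, let $\widehat S$ be the completion of $\mathcal O[H_1(L;\mathbb Z)]$ at $\rho$, and put $\widehat M_K=M_K\otimes\widehat S$.

**Proposition 3.2.** *Let $K$ be a brane over $A$ which, over $k$, lies in the toroidal summand of an isolated critical point $\rho$. Then $HF^*(K,K;\mathcal O)\cong H^*\operatorname{End}(\widehat M_K)$.*

*Proof.* The Jacobian ring of $W$ over $\widehat S$ is finite-dimensional modulo $\pi$, so it is finite over $\mathcal O$ by completeness. The cohomology of $\operatorname{End}(\widehat M_K)$ is finitely generated over this ring, and hence over $\mathcal O$. By Theorem 3.1, the map $\Phi\colon CF^*(K,K;\mathcal O)\to\operatorname{End}(\widehat M_K)$ is a quasi-isomorphism modulo $\pi$. Apply Lemma 2.1. ∎

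### 3.2. Non-degenerate critical points

*Proof of Theorem A.* Let $m$ be the multiplicity of $\widehat M_K/\pi$. By Theorem 3.1,
$$HF^*(K,K;k)\cong H^*\operatorname{End}(N^{\oplus m}),$$
which has dimension $2m^2$. The assertions about $\mu$ and $\chi_{\mathfrak p}(K)$ follow from Propositions 2.4 and 3.2.

If $\chi_{\mathfrak p}(K)\neq0$, or if $m$ is odd, then $\mu\neq0$. So $\operatorname{ch}_r(E_K)$ is non-zero in the $\ell$-adic cohomology of $F_\lambda$ over $\overline{\mathbb K}$. This cohomology is unchanged by extension of algebraically closed fields, and is compatible with singular cohomology. Hence the algebraic class $\operatorname{ch}_r(E_K)$ is non-zero in $H^{2r}(F_\lambda(\mathbb C);\mathbb Q)$. ∎

### 3.3. Degenerate critical points on threefolds

When $n=3$, divisor classes can replace the normal form. The local argument below uses Hochster's theta invariant and follows Dao and Kurano [DaK].

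**Proposition 3.3.** *Let $n=3$, let $\mathfrak p$ have any residue characteristic, and let $K$ be as in Proposition 3.2. Suppose that $F_\lambda$ is normal and that $W-\lambda$ is irreducible over $k$. If $\chi_{\mathfrak p}(K)$ is defined and non-zero, then $\det E_K$ has infinite order in the Picard group of the complex surface $F_\lambda^\circ$.*

*Proof.* The ring $R=\widehat S/(W-\lambda)$ is a three-dimensional hypersurface. Its singular locus lies in the critical locus of $W$, which has dimension at most one. So $R$ is normal.

By Proposition 3.2, $H^*\operatorname{End}(\widehat M_K)$ has finite length. Hence the 2-periodic complex $\overline M=\widehat M_K\otimes R$ is locally contractible away from the closed point. For a finitely generated $R$-module $G$, put
$$\Theta(G)=\chi(\operatorname{Hom}_R(\overline M,G)).$$
This is additive in $G$. It vanishes on $R$, since the dual of $\overline M$ is exact. It vanishes on $k$, since $\overline M^0$ and $\overline M^1$ have equal rank.

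We claim that $\Theta$ also vanishes on every one-dimensional quotient domain $G$ of $R$. We may replace $G$ by its normalisation, a discrete valuation ring. Up to sign, $\Theta(G)$ is then the valuation of the torsion of the generically exact complex $\overline M\otimes G$.

This torsion is the restriction of the isomorphism $\det\overline M^0\cong\det\overline M^1$ given by exactness on the punctured spectrum of $R$. In terms of bases, that isomorphism is a unit on the punctured spectrum. By normality it is a unit of $R$, which proves the claim.

The Grothendieck group of finitely generated $R$-modules, modulo $[R]$ and modules of codimension at least two, is the class group $\operatorname{Cl}(R)$. So $\Theta(G)$ depends only on the divisor class of $\det G$.

The natural surjection from $\widehat M_K$ to its cokernel has a contractible factorisation as kernel. Therefore $\Theta(\operatorname{cok}\widehat M_K)=\chi_{\mathfrak p}(K)\neq0$, and $\det\operatorname{cok}\widehat M_K$ has infinite order in $\operatorname{Cl}(R)$.

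Suppose that $\det E_K$ were torsion over $\mathbb C$. By specialising and taking a norm, it would be torsion over the fraction field of $A$, and so over $\mathbb K$. The scheme $\{W=\lambda\}$ over $\mathcal O$ is normal, and its special fibre is a principal prime divisor. So the class of $\det\operatorname{cok}M_K$ would be torsion on this scheme, and hence in $\operatorname{Cl}(R)$. This is a contradiction. ∎

## 4. Cycles on the mirror of projective space

From now on $X=\mathbb{CP}^n$, with $n=2r+1\geq3$, and $L$ is the Clifford torus. Thus
$$T=\{z_0z_1\cdots z_n=1\},\qquad W=z_0+z_1+\dots+z_n.$$
The critical points are $(\zeta,\dots,\zeta)$ with $\zeta^{n+1}=1$, and the critical values are $(n+1)\zeta$. Cohomology has rational coefficients unless stated otherwise. We write $\operatorname{Gr}^j$ for the graded pieces of the Hodge filtration.

### 4.1. Smooth fibres

**Lemma 4.1.** *Suppose that $F_\lambda$ is smooth. Then $H^i(F_\lambda)=H^i(T)$ for $i<n-1$, and*
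$$H^{n-1}(F_\lambda)=H^{n-1}(T)\oplus V_\lambda.$$
*Here $V_\lambda$ is the part of weight $n-1$. It has rank $n$ and Hodge numbers $(1,\dots,1)$.*

*Proof.* The polynomial $W-\lambda$ is non-degenerate with respect to its Newton simplex, whose Ehrhart series has numerator $1+t+\dots+t^n$.

By Danilov and Khovanskii [DK] (see also [Bat]), restriction from $T$ is an isomorphism below degree $n-1$ and is injective in degree $n-1$. The dimensions of $\operatorname{Gr}^0,\dots,\operatorname{Gr}^{n-1}$ of the cokernel are the non-constant coefficients of this numerator, so they all equal $1$.

By Hodge symmetry, the average weight of the cokernel is then $n-1$. All its weights are at least $n-1$, since $F_\lambda$ is smooth, so it is pure. Finally, $H^{n-1}(T)$ has weight $2n-2$, which gives the splitting. ∎

Call an integer $\lambda$ *special* if $F_\lambda$ is smooth and carries a vector bundle $E$, defined over $\mathbb Q$, with $\operatorname{ch}_r(E)\neq0$. This class then spans the $(r,r)$ part of $V_\lambda$.

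**Proposition 4.2.** *If $n\equiv3\pmod4$, then every special $\lambda$ satisfies $|\lambda|<n+1$.*

*Proof.* Let $\sigma$ be complex conjugation on $F_\lambda(\mathbb C)$. Since $E$ is real, $\sigma^*E\cong\overline E$. So $\sigma^*$ acts on $\operatorname{ch}_r(E)$ by $(-1)^r=-1$. It interchanges the other Hodge summands of $V_\lambda$ in pairs, so its trace on $V_\lambda$ is $-1$.

On $H^i(T)$ it acts by $(-1)^i$. The Lefschetz formula and Lemma 4.1 give
$$\chi(F_\lambda(\mathbb R))=\sum_{i=0}^{n-1}\binom ni-1=2^n-2.$$

We now compute the left side directly. There are $2^n$ possible sign patterns for $(z_0,\dots,z_n)\in T(\mathbb R)$, and $2^n-2$ of them involve both signs.

Fix such a mixed pattern, with $i$ positive and $j$ negative entries. Write the positive entries as $\alpha\xi$ and the negative entries as $-\beta\xi'$, where $\alpha,\beta>0$ and $\xi,\xi'$ lie in open standard simplices. The equations of $F_\lambda$ prescribe $\alpha-\beta$ and $\alpha^i\beta^j$, and they have a unique positive solution. So this part of $F_\lambda(\mathbb R)$ is a product of open simplices, and contributes $1$.

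On the positive orthant, $W$ is proper and strictly convex in logarithmic coordinates, with minimum $n+1$. The negative orthant is symmetric. If $|\lambda|>n+1$, these two orthants together contribute one sphere $S^{2r}$. This would give $\chi(F_\lambda(\mathbb R))=2^n$, a contradiction. ∎

### 4.2. Large integer fibres

In the remaining dimensions we use André's method [An] of deriving relations between values of G-functions from an exceptional cycle. We need the following theorem of Bombieri and the Chudnovskys ([Bo], [CC]; see [An, Chapters VI and VII]).

> Let $f_1,\dots,f_d\in\mathbb Q[[s]]$ be G-functions which are linearly independent over $\mathbb Q(s)$, and whose $\mathbb Q(s)$-span is closed under differentiation. Then the values $f_i(1/B)$ are linearly independent over $\mathbb Q$ for all sufficiently large integers $B$.

**Proposition 4.3.** *If $n\geq5$, there are only finitely many special integers.*

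*Proof.* Put $s=\lambda^{-(n+1)}$ and $\vartheta=s\,d/ds$. Rescaling identifies $F_\lambda$ with $\{\sum z_i=1,\ \prod z_i=s\}$. So the $V_\lambda$ form a flat bundle $\mathcal V$, defined over $\mathbb Q$, on the complement of $s=0$ and $s=(n+1)^{-(n+1)}$. This is the hypergeometric connection of the Dwork family, and we recall three facts about it.

- The residue form $\omega$ and its derivatives $\vartheta\omega,\dots,\vartheta^{n-1}\omega$ generically form a basis.
- The monodromy group is Zariski dense in $O(n)$ ([BH], [Ka]).
- The periods of $\omega$ over rational cycles form the $\mathbb Q$-span of $(2\pi i)^{2r-j}I_j$ for $0\leq j<n$ (see [Ir]). Here $I_j$ is the coefficient of $u^j$ in
$$I(s,u)=\sum_{d\geq0}\frac{\Gamma(1+(n+1)(d+u))}{\Gamma(1+d+u)^{n+1}}\,s^{d+u}.$$

Factor out the leading coefficient, writing $I=\gamma(u)J$. Then $\gamma(u)=1+\kappa\pi^2u^2+O(u^3)$ with $\kappa\in\mathbb Q$. Also $J=s^u\sum_j y_j(s)u^j$, where the $y_j\in\mathbb Q[[s]]$ are G-functions.

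Let $e_0,e_1,e_2$ be the flat functionals on $\mathcal V$ whose values on $\omega$ are the coefficients of $1,u,u^2$ in $J$. They are linearly independent. Consider the flat polynomial functions
$$\mathsf A=e_0^{\,2r-2},\qquad \mathsf B=(e_1^2-2e_0e_2)^r.$$
The terms in $\log s$ cancel in $e_1^2-2e_0e_2$. So the polarisations of $\mathsf A$ and $\mathsf B$, evaluated on the $\vartheta^i\omega$, are G-functions in $\mathbb Q[[s]]$.

Regard $\psi=(\mathsf A,\mathsf B)$ as a flat functional on
$$\mathcal E=\operatorname{Sym}^{2r-2}\mathcal V\oplus\operatorname{Sym}^{2r}\mathcal V.$$
The sections over $\mathbb Q(s)$ on which $\psi$ vanishes identically span a flat subbundle $\mathcal N$. Choose monomials in the $\vartheta^i\omega$ which generically form a basis of $\mathcal E/\mathcal N$, and apply the quoted theorem to their images under $\psi$. We obtain the following for all sufficiently large $|\lambda|$: any $\mathbb Q$-rational vector in the fibre of $\mathcal E$ which is killed by $\psi$ lies in $\mathcal N$. Such a vector is killed by every monodromy translate of $\psi$, and hence by its whole $O(n)$-orbit.

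Suppose that such a $\lambda$ is special. Let $\xi\neq0$ be the algebraic de Rham class $\operatorname{ch}_r(E)$. It is defined over $\mathbb Q$, and its periods lie in $(2\pi i)^r\mathbb Q$. Therefore $e_j(\xi)\in(2\pi i)^{j-r}\mathbb Q$ for $j=0,1,2$.

It follows that $\mathsf A(\xi)$ and $\mathsf B(\xi)$ both lie in $(2\pi i)^{-r(2r-2)}\mathbb Q$. So $\alpha\mathsf A(\xi)+\beta\mathsf B(\xi)=0$ for some rationals $\alpha,\beta$, not both zero.

Apply the previous conclusion to the vector $(\alpha\xi^{2r-2},\beta\xi^{2r})$. We find that $\alpha\mathsf A+\beta\mathsf B$ vanishes on the $O(n)$-orbit of $\xi$. The closure of this orbit is a level set of a quadratic form of rank $n>3$. But $\alpha\mathsf A+\beta\mathsf B$ is a non-zero polynomial in only three linear coordinates, so it is not divisible by the equation of that level set. This is a contradiction. ∎

### 4.3. Nodal fibres

The singular fibres are all isomorphic, by rescaling. So take $F=F_{n+1}$, with node $o=(1,\dots,1)$, and put $F^\circ=F\setminus\{o\}$.

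The link $\Sigma$ of the node is the unit tangent bundle of $S^{2r}$. It has a cell structure $S^{2r-1}\cup_2e^{2r}\cup e^{4r-1}$, in which $S^{2r-1}$ is a fibre. In particular it is a rational homology sphere.

**Lemma 4.4.** *We have $H^i(F^\circ)=H^i(T)$ for $i<2r$. Every algebraic vector bundle on $F^\circ$ has $\operatorname{ch}_j=0$ for $1\leq j\leq r$.*

*Proof.* Since $\Sigma$ is a rational homology sphere, $H^i(F)=H^i(F^\circ)$ for $i\leq2r$.

The polynomial $W$ is non-degenerate along every proper face of its Newton simplex, so there are no vanishing cycles at infinity. Thus $F$ has the same cohomology as a nearby fibre below degree $2r$. Also $H^{2r+1}(F)=0$, because $F$ is affine. The vanishing cycle sequence [PS] is therefore an exact sequence of mixed Hodge structures
$$0\to H^{2r}(F)\to H^{2r}_{\lim}\to\mathbb Q(-r)\to0.$$
By Lemma 4.1, $\operatorname{Gr}^rH^{2r}_{\lim}$ is one-dimensional. Hence $\operatorname{Gr}^rH^{2r}(F^\circ)=0$.

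For $1\leq j<r$, the group $H^{2j}(F^\circ)=H^{2j}(T)$ has type $(2j,2j)$. So for each $1\leq j\leq r$ there is no non-zero class of type $(j,j)$ in $H^{2j}(F^\circ)$. ∎

**Proposition 4.5.** *Every factorisation of $W-(n+1)$ over $\mathbb C[T]$ has even multiplicity at $o$.*

*Proof.* Let $m$ be the multiplicity, and let $E$ be the cokernel bundle on $F^\circ$. Write $\Sigma'=S^{2r-1}\cup_2e^{2r}$, so that $\widetilde{KU}{}^0(\Sigma')\cong H^{2r}(\Sigma';\mathbb Z)=\mathbb Z/2$.

*Step 1: the reduced class of $E|_{\Sigma'}$ is $m$ modulo $2$.* Near $o$, the bundle $E$ is the sum of $m$ copies of $\operatorname{cok}N$ and a trivial bundle. As in Proposition 2.4, the reduced class of $\operatorname{cok}N$ is $\pm[\mathcal O_\Lambda]$, where $\Lambda=\{x=z=0\}$.

The leading term of $[\mathcal O_\Lambda]$ is the dual class of $\Lambda\cap\Sigma$ [AH]. Now $\Sigma$ is a circle bundle over the projective quadric of dimension $2r-1$, and $\mathbb P(\Lambda)$ generates the integral cohomology of that quadric in degree $2r$. By the Gysin sequence, its pullback generates $H^{2r}(\Sigma;\mathbb Z)=H^{2r}(\Sigma';\mathbb Z)$.

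*Step 2: the fibre $S^{2r-1}$ bounds a punctured torus in $F^\circ$.* Let $z_1,\dots,z_{2r}$ range over the unit circle. On $F$, the remaining coordinates $z_0$ and $z_n$ have sum $\alpha=n+1-\sum_{j=1}^{2r}z_j$, and their product $\beta$ has modulus $1$.

We have $|\alpha|>2$ unless $z_1=\dots=z_{2r}=1$. Away from that point there is thus a unique solution with $|z_n|<1$. This defines a continuous map from the $2r$-torus to $F$ which meets $o$ exactly once.

Writing $z_j=e^{i\phi_j}$, we find
$$(z_0-z_n)^2=\alpha^2-4\beta=2\sum\phi_j^2+\Big(\sum\phi_j\Big)^2+O(|\phi|^3).$$
The quadratic term is positive definite. So in suitable linear coordinates the tangent cone at $o$ is $\sum w_j^2=0$, and the rescaled images of small spheres converge to $\{(\phi,i):\phi\in\mathbb R^{2r},\ |\phi|=1\}$. This is a fibre of the projection $w\mapsto\operatorname{Im}w$ from $\Sigma$ to $S^{2r}$.

*Step 3.* Glue the punctured torus to $\Sigma'$ along $S^{2r-1}$. We obtain a $2r$-dimensional complex $C$ with a map to $F^\circ$. Its top cell is attached along twice a null-homologous sphere, so $H^*(C;\mathbb Z)$ is torsion-free. Hence the Chern character is injective on $KU^0(C)$.

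By Lemma 4.4, $E$ is stably trivial on $C$, and therefore on $\Sigma'$. By Step 1, $m$ is even. ∎

## 5. Worked examples

Over an algebraically closed field, $QH^*(\mathbb{CP}^n)$ is the Jacobian ring of $W$ [S1, §1.1], so every summand of the Fukaya category is toroidal. If the characteristic does not divide $n+1$, the critical points are non-degenerate and have distinct critical values. If $n=3$ and the characteristic is $2$, there is only one critical point.

In both cases, a brane with non-zero Floer cohomology lies in a single toroidal summand, and its disc count is the corresponding critical value.

### 5.1. Odd-dimensional projective spaces

*Proof of Theorem B(i).* If the Floer cohomology is non-zero, then $F_\lambda$ is nodal. By Theorem 3.1 the dimension is $2m^2$, where $m$ is the multiplicity of $M_K$ at the node. By Proposition 4.5, $m$ is even. ∎

**Lemma 5.1.** *Let $K$ be a brane over $A$, and suppose that $\mathfrak p\nmid n+1$. If $\dim HF^*(K,K;k)$ is not divisible by $8$, then $F_\lambda$ is smooth.*

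*Proof.* The multiplicity $m$ of $\widehat M_K/\pi$ is odd. Suppose that $\lambda$ is a critical value. Distinct critical values remain distinct modulo $\mathfrak p$, so $\lambda=c$.

By Proposition 2.2, the reduced part of $\widehat M_K$ is $N(Z)$ with $Z^2=0$. Restrict to the lifted critical point and invert $\pi$. The resulting complex has differential $Z\varepsilon$, so its cohomology has dimension $2^{r+1}(m-2\operatorname{rank}Z)$.

Thus $M_K$ has odd multiplicity at the node in characteristic $0$. This contradicts Proposition 4.5. ∎

*Proof of Theorem B(ii).* Take $A=\mathbb Z$. The fibre $F_\lambda$ is smooth by Lemma 5.1, so $\lambda$ is special by Theorem A. Propositions 4.2 and 4.3 give the bounds on $|\lambda|$.

In Proposition 2.2 we have $m>0$, $Z\equiv0\pmod p$ and $Z^2=\lambda-c$. So $p^2$ divides $\lambda-c$ in $\mathcal O$. It therefore divides the non-zero integer $\lambda^{n+1}-(n+1)^{n+1}$. ∎

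**Example 5.2.** For $\mathbb{CP}^7$ we need an odd prime $p$ with $p^2\mid 8^8-\lambda^8$ and $|\lambda|\leq7$. The only solutions are $(p,\lambda)=(3,\pm1)$ and $(5,\pm6)$. So one can take $\Pi_7=\{2,3,5\}$ in Corollary C.

### 5.2. Projective three-space

**Lemma 5.3.** *Let $K\subset\mathbb{CP}^3$ be a brane over $A$, and suppose that some $\chi_{\mathfrak p}(K)$ is defined and non-zero. Then $F_\lambda$ is smooth and $c_1(E_K)\neq0$ in $H^2(F_\lambda)$.*

*Proof.* The Newton polytope of $W-\lambda$ is a simplex with primitive edges, so $W-\lambda$ is irreducible over every field. The surface $F_\lambda$ is smooth or nodal, hence normal. By Proposition 3.3, $\det E_K$ has infinite order on $F_\lambda^\circ$.

By Lemmas 4.1 and 4.4, $H^1(F_\lambda^\circ)=H^1(T)$ has weight $2$. So a smooth compactification of $F_\lambda^\circ$ has $b_1=0$. Extend $\det E_K$ to such a compactification.

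If $c_1(E_K)$ vanished on $F^\circ_\lambda$, the class of the extension would be a rational combination of boundary curves. Since $b_1=0$, this would make $\det E_K$ torsion on $F^\circ_\lambda$. Hence $c_1(E_K)\neq0$, and Lemma 4.4 excludes the nodal case. ∎

*Proof of Theorem D.* For $|\lambda|=0,1,2,3$, the number $256-\lambda^4$ equals $256$, $255$, $240$, $175$ respectively. The only one divisible by the square of an odd prime is $175=5^2\cdot7$. So (i) follows from Theorem B(ii).

For (ii), finiteness for rational homology spheres follows from Theorem B(i). Suppose that $\chi_p(K)\neq0$. By Lemma 5.3 the integer $\lambda$ is special, so $|\lambda|\leq3$ by Proposition 4.2.

By Proposition 3.2, $\widehat M_K$ is not contractible. So $W-\lambda$ lies in the square of the maximal ideal of $\widehat S$. Evaluating at a critical point over $\mathcal O$ lifting $\rho$ shows that $p^2$ divides $\lambda-c$.

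For odd $p$ this gives $p=5$ and $\lambda=\pm3$, as before. For $p=2$ we use the critical point $(1,1,1,1)$, with $c=4$, and get $\lambda=0$. The two cases are mutually exclusive, so only one prime contributes to $|HF^0|/|HF^1|$. ∎

### 5.3. Complex multiplication

The surfaces $F_\lambda$ for $n=3$ are open subsets of the mirror quartic K3 surfaces. Their period map is modular ([Do], [NS]). If $F_\lambda$ is smooth and $\lambda^4=t(\tau)$, then
$$V_\lambda\cong\operatorname{Sym}^2H^1\big(\mathbb C/(\mathbb Z+\tau\mathbb Z)\big)$$
as rational Hodge structures. The right side contains a non-zero Hodge class exactly when $\tau$ is imaginary quadratic.

*Proof of Theorem E.* The first assertion follows from this fact and Lemma 5.3.

For the second, let $p$ be odd, and let $K$ be a brane over $\overline{\mathbb F}_p$ whose Floer cohomology has dimension not divisible by $8$. Its local system takes values in roots of unity of order prime to $p$. It therefore lifts to a cyclotomic ring of integers, and the lifted disc count $\lambda$ lies in $\mathbb Q^{\mathrm{ab}}$.

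By Lemma 5.1 and Theorem A, $\lambda^4\neq256$ and $V_\lambda$ contains a non-zero Hodge class. So $\lambda^4=t(\tau)$ with $\tau$ imaginary quadratic. Since $p$ divides the norm of $\lambda^4-256$, it suffices to show that there are only finitely many such $\lambda$.

We have $j(\tau)=(f+256)^3/f^2$, and $f$ satisfies a quadratic equation over $\mathbb Q(t)$. So $j(\tau)$ has degree at most $2$ over $\mathbb Q^{\mathrm{ab}}$.

Let $d$ be the discriminant of the order attached to $\tau$, and let $\operatorname{Cl}$ be its class group. The ring class field $\mathbb Q(\sqrt d,j(\tau))$ has generalised dihedral Galois group over $\mathbb Q$, with commutator subgroup $\operatorname{Cl}^2$ [Co, §§9, 11]. Hence $|\operatorname{Cl}^2|\leq2$.

Genus theory then gives $|\operatorname{Cl}|=O(|d|^\epsilon)$ for every $\epsilon>0$. Siegel's bound $|\operatorname{Cl}|\gg|d|^{1/2-\epsilon}$ leaves finitely many $d$. So there are finitely many possibilities for $j(\tau)$, for $f(\tau)$, and finally for $\lambda$. ∎

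**Example 5.4.** For $\mathbb{RP}^3$ we have $t=0$, so $f=-64$ and $j=1728$. For the Chiang Lagrangian we have $t=81$, so $f=\tfrac12(-47\pm45\sqrt{-7})$ and $j=-3375$. These two Lagrangians thus correspond to complex multiplication by $\mathbb Q(i)$ and $\mathbb Q(\sqrt{-7})$.

For the Chiang Lagrangian at $p=5$ we have $m=1$ and $v_5(\lambda-c)=2$. Theorem A gives $\chi_5=1$, in agreement with the group $\mathbb Z/5$ computed in [EL].
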